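# The edge heat current and the chiral central charge of interacting lattice fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two-dimensional lattice fermions with a gapped bulk and an edge at which arbitrary bounded, rapidly decaying interactions act. We prove that the equilibrium energy current along the edge exceeds its ground-state value by $\frac{\pi}{12}cT^2$, up to an error smaller than every power of the temperature $T$. The coefficient $c$ depends only on the phase of the bulk ground state.

This has three consequences. (i) For weak many-body perturbations of a gapped quadratic Hamiltonian, $c$ is half the Chern number of the Bogoliubov–de Gennes operator, so the thermal Hall conductance is quantized. (ii) The edge current defines an additive invariant of all invertible phases, without any symmetry or weak-coupling assumption. (iii) An invertible phase with $c\neq0$ contains no ground state of commuting projections with local topological order.

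The proof rests on a Bloch theorem for energy currents that requires no decay of correlations along the edge.

## 1 Introduction

The edge of a chiral insulator or superconductor is expected to carry heat at a rate that no modification of the edge can change. In units $\hbar=k_{\rm B}=1$, the predicted energy current is $\frac{\pi}{12}cT^2$, where $c$ is the chiral central charge of the bulk [KF97, RG00, CHZ02, Ki06]. The usual derivation assumes that the edge is described by a conformal field theory. We prove the law for microscopic lattice systems, assuming only that the edge interactions are bounded and decay rapidly. To our knowledge, this is the first proof of thermal Hall quantization for interacting lattice fermions.

Our starting point is the class of systems studied by Teufel [T26]. The bulk interaction is $\Phi_{\mathsf k}+\lambda\mathcal V$, where $\Phi_{\mathsf k}$ is quadratic and gapped, $\mathcal V$ is an even many-body interaction, and $|\lambda|$ is small. Teufel shows that low-energy states agree with the bulk ground state far from a boundary, whatever the boundary interaction. We show that the bulk also determines the heat current at the boundary itself.

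Restrict the system to a half-plane and add a boundary interaction, which need not be weak, translation invariant, or charge conserving. Let $\rho_\beta$ be any equilibrium state at inverse temperature $\beta$, and let $\rho_\infty$ be any ground state. If $J$ is the energy current through a cut reaching from the edge to depth $\beta$, then
$$
\rho_\beta(J)-\rho_\infty(J)=\frac{\pi}{12}\,\frac{\nu}{2}\,\beta^{-2}+O(\beta^{-\infty}),
$$
where $\nu\in\mathbb Z$ is the Chern number of the free Bogoliubov–de Gennes operator $\mathsf k$ (Theorem 3.3). The half-integer case of a $p+ip$ superconductor is included.

The underlying result, Theorem 3.1, is nonperturbative. It gives the $T^2$ law under two hypotheses. The equilibrium states must be close to the ground state deep in the bulk. The ground state must also become equivalent to a ground state of commuting projections after a second layer is added. Theorem 3.2 verifies both hypotheses for every invertible state, using a Hamiltonian constructed from that state. This gives a microscopic definition of the chiral central charge as a real-valued invariant of invertible phases.

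Section 2 introduces the setting, and Section 3 states the results. Section 4 establishes elementary properties of the current. Section 5 proves the Bloch theorem, and Section 6 derives the $T^2$ law. Section 7 controls the bulk at low temperature, and Section 8 computes $c$.

## 2 Setting

### 2.1 Algebras, Hamiltonians, and equilibrium states

We write $p=(p_1,p_2)$ for the sites of $\mathbb Z^2$ and use the maximum distance. Let $B_r(p)$ be the ball of radius $r$ about $p$, and let $X^{(r)}$ be the $r$-neighborhood of a set $X$.

Each site carries the same finite number of fermionic modes. They generate the local algebras $\mathcal A_X$ and the quasi-local algebra $\mathcal A$. We denote the Fock vacuum state by $\Omega$, the number operator at $p$ by $n_p$, and the tracial conditional expectation onto $\mathcal A_X$ by $\mathbb F_X$. Systems are stacked with the graded tensor product $\widehat\otimes$. All states are assumed even. The general results also hold for spin systems, with every spin operator counted as even.

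A nonincreasing function $G:[0,\infty]\to[0,\infty)$ is *rapid* if it decays faster than every inverse power. The letter $G$ always denotes such a function and may change from line to line. We also write $O(w^{-\infty})$ for a quantity bounded by $G(w)$.

An operator $A$ is *localized at $p$* if $\|A\|\le G(0)$ and $\operatorname{dist}(A,\mathcal A_{B_r(p)})\le G(r)$ for all $r$. A *Hamiltonian* is a family $h=(h_p)$ of even self-adjoint operators such that $h_p$ is localized at $p$, with a common $G$. A rapidly decaying interaction $\Phi$ gives the Hamiltonian $h_p=\sum_{Z\ni p}|Z|^{-1}\Phi(Z)$.

The derivation $\delta(A)=\sum_p[h_p,A]$ generates a dynamics $\tau$. We use the Lieb–Robinson bound in the following standard form [KSo22, BTW]: if $A$ is localized at $p$, then for every $n$ there are $C,k$ such that
$$
\operatorname{dist}\bigl(\tau_t(A),\mathcal A_{B_r(p)}\bigr)\le C(1+|t|)^k(1+r)^{-n}. \tag{2.1}
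$$

An *equilibrium state* at $\beta\in[1,\infty]$ is a KMS state if $\beta<\infty$ and a ground state if $\beta=\infty$. Let $(\pi,\psi)$ be its GNS representation and cyclic vector, and let $L$ be the generator of the dynamics with $L\psi=0$. Then $L\ge0$ for $\beta=\infty$, while for $\beta<\infty$
$$
\|e^{-\beta L/2}\pi(A)\psi\|=\|\pi(A^*)\psi\| \tag{2.2}
$$
(see [BR97]). By Jensen's inequality, every equilibrium state $\rho$ is *passive* [PW78]:
$$
\rho\bigl(V^*\delta(V)\bigr)\ge0\qquad\text{for every local unitary }V. \tag{2.3}
$$
The stack of two equilibrium states at the same $\beta$ is an equilibrium state of the stacked Hamiltonian.

### 2.2 Edges and their energy current

We call $h$ a *bulk Hamiltonian* for a state $\omega$ in either of two cases:

- $h$ is *adapted* to $\omega$, meaning that $\omega(h_p^2)=0$ for all $p$;
- $\omega$ is a *gapped ground state*, meaning that $L\ge0$ and that zero is a simple isolated eigenvalue of $L$.

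Lemma 4.2 reduces the second case to the first.

**Definition 2.1 (Edge).** An *edge* of $h$ is a Hamiltonian $\hat h$ such that
$$
\|\hat h_p-h_p\|\le G(p_2)\quad(p_2\ge0),\qquad \|\hat h_p\|\le G(|p_2|)\quad(p_2<0).
$$

For example, delete all interaction terms that are not contained in the half-plane $p_2\ge0$, and add any uniformly bounded, rapidly decaying interaction near its boundary. We write $\hat\delta$ and $\hat\tau$ for the derivation and dynamics of an edge. Duhamel's formula and (2.1) give, for $A$ localized at a site $p$ with $p_2\ge0$ and for every $n$,
$$
\|\hat\tau_t(A)-\tau_t(A)\|\le C(1+|t|)^k(1+p_2)^{-n}. \tag{2.4}
$$

For $a\in\mathbb R$ and $w\ge1$, divide the lattice into a left, a right, and an upper region:
$$
\mathrm L=\{p_1\le a,\ p_2\le w\},\qquad \mathrm R=\{p_1>a,\ p_2\le w\},\qquad \mathrm U=\{p_2>w\}.
$$
Write $H_X=\sum_{p\in X}\hat h_p$, with commutators of such sums understood term by term. The *edge current* is the rate at which energy passes from $\mathrm L$ to $\mathrm R$:
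$$
J_{a,w}:=i[H_{\mathrm L},H_{\mathrm R}]=\sum_{p\in\mathrm L,\ q\in\mathrm R}i[\hat h_p,\hat h_q]. \tag{2.5}
$$
The series converges in norm. Since $J_{a,w}$ is even, nothing is lost by considering only even equilibrium states.

**Definition 2.2 (Cold edge).** A *cold edge* of $\omega$ consists of a bulk Hamiltonian $h$ for $\omega$, an edge $\hat h$, and equilibrium states $(\rho_\beta)_{\beta\in[1,\infty]}$ of $\hat h$ such that
$$
|\rho_\beta(A)-\omega(A)|\le |X|\,\|A\|\,G(\min\{\beta,D\}) \tag{2.6}
$$
for every $D\ge0$, every finite $X\subset\{p_2\ge D\}$, and every $A\in\mathcal A_X$.

This condition concerns only the bulk. It places no restriction on the states near the boundary.

### 2.3 Phases and partners

A parity-preserving automorphism $\alpha$ is *local* if, for all finite $X$ and $A\in\mathcal A_X$,
$$
\operatorname{dist}\bigl(\alpha^{\pm1}(A),\mathcal A_{X^{(r)}}\bigr)\le|X|\,\|A\|\,G(r).
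$$
Two states are *in the same phase* if they are related by a local automorphism after both are stacked with Fock vacua. A state $\omega$ is *invertible* if $(\omega\widehat\otimes\omega')\circ\alpha=\Omega$ for some state $\omega'$ and some local automorphism $\alpha$.

**Definition 2.3 (Commuting state).** A state $\omega$ is *commuting* if there are $r_0\ge1$ and commuting even projections $\Pi_q\in\mathcal A_{B_{r_0}(q)}$ with $\omega(\Pi_q)=1$ that satisfy the following local topological order condition. For every ball $B=B_r(p)$, set $\Pi^B:=\prod_{|q-p|\le r_0(r+1)}\Pi_q$. Then
$$
\Pi^BA\,\Pi^B=\omega(A)\,\Pi^B\qquad(A\in\mathcal A_B). \tag{2.7}
$$

The Fock vacuum and the toric-code vacuum are commuting [BHM10], and so is every stack of commuting states.

**Definition 2.4 (Partner).** A *partner* of $\omega$ is a state $\omega'$ that has a cold edge and for which $(\omega\widehat\otimes\omega')\circ\alpha$ is commuting for some local automorphism $\alpha$. We denote by $\mathcal P$ the class of states that have both a cold edge and a partner.

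### 2.4 Weakly interacting fermions

Let $\gamma_u$ be the Majorana generators. For a matrix $\mathsf k=\mathsf k^*=-\overline{\mathsf k}$, put $Q(\mathsf k)=\frac14\sum_{u,v}\mathsf k_{uv}\gamma_u\gamma_v$, and let $\Phi_{\mathsf k}$ be the corresponding interaction. Assume that $\mathsf k$ decays exponentially and has no spectrum in $(-g,g)$. Let $\mathcal V$ be an even interaction with
$$
\sup_p\sum_{Z\ni p}|Z|\,e^{\mu(\operatorname{diam}Z)^\theta}\|\mathcal V(Z)\|<\infty
$$
for some $\mu>0$ and $0<\theta\le1$. We use three results from [T26, Proposition 2.6, Corollary 3.2, Lemmas 4.2 and 5.3]. They hold for $|\lambda|\le\lambda_*$, with some $\lambda_*>0$.

**(T1)** The interaction $\Phi_{\mathsf k}+\lambda\mathcal V$ has a unique ground state $\omega_\lambda$. It is gapped and is related to $\omega_0$ by a local automorphism.

**(T2)** Let $\omega_{\rm aux}$ and $\tau^{\rm aux}$ be the ground state and dynamics of an auxiliary layer with interaction $\Phi_{-\mathsf k}$. There is a local automorphism $\alpha$ with $(\omega_\lambda\widehat\otimes\omega_{\rm aux})\circ\alpha=\Omega$.

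**(T3)** Let $a_{p,j}$ be the annihilation operators of the stack, and put $\tilde n_p=\alpha(n_p)$. There is a Schwartz function $f$, whose transform $\int f(t)e^{itE}dt$ vanishes for $E\ge-3g/4$, such that
$$
F_{p,j}:=\int f(t)\,(\tau_t\widehat\otimes\tau_t^{\rm aux})\bigl(\alpha(a_{p,j})\bigr)\,dt
$$
satisfies the local excitation detectability inequality
$$
\tilde n_p\le2\sum_jF_{p,j}^*F_{p,j}+\sum_q\mathscr K(p,q)\,\tilde n_q. \tag{2.8}
$$
Here $\mathscr K\ge0$, and $\sup_p\sum_qe^{\mu'|p-q|^{\theta'}}\mathscr K(p,q)<1$ for some $\mu'>0$ and $0<\theta'<1$.

We also use the one-particle bulk–edge correspondence of Elbau and Graf [EG02]. Let $\hat{\mathsf k}$ be the restriction of $\mathsf k$ to $p_2\ge0$, and let $\mathbf 1_+$ be the indicator of $p_1>0$. For $\phi\in C_c^\infty(-g,g)$, the operator $\phi(\hat{\mathsf k})\,i[\hat{\mathsf k},\mathbf 1_+]$ is trace class, and
$$
2\pi\operatorname{tr}\bigl(\phi(\hat{\mathsf k})\,i[\hat{\mathsf k},\mathbf 1_+]\bigr)=\nu\int\phi(E)\,dE. \tag{2.9}
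$$
The integer $\nu$ is the Chern number of the Fermi projection of $\mathsf k$, with its sign fixed by this formula. For a number-conserving model, $\nu$ is twice the usual Chern number.

## 3 Main results

### 3.1 The universal edge current

**Theorem 3.1 (Edge current).** *For every $\omega\in\mathcal P$ there is a number $c(\omega)\in\mathbb R$ with the following property. For each bulk Hamiltonian $h$ of $\omega$ there are constants $\mu_{a,w}$ such that every cold edge with bulk Hamiltonian $h$ satisfies*
$$
\sup_{a\in\mathbb R}\ \sup_{\beta\in[w,\infty]}\Bigl|\rho_\beta(J_{a,w})-\mu_{a,w}-\frac{\pi}{12}\,c(\omega)\,\beta^{-2}\Bigr|=O(w^{-\infty}). \tag{3.1}
$$
*If $h$ is adapted, then $\mu_{a,w}=0$.*

The constant $\mu_{a,w}$ accounts for currents that circulate in the bulk ground state near the end of the cut. It depends neither on the edge nor on the temperature, so it cancels when two temperatures are compared. With $w=\beta$, the error is $O(T^\infty)$. The difference quotient of the current between two comparable, polynomially separated temperatures is therefore the thermal Hall conductance $\frac{\pi}{6}cT$, evaluated at their mean.

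If $c\ne0$, the current approaches its ground-state value like $T^2$. No boundary interaction can make this approach exponentially fast in $1/T$, as it would be for a thermally activated edge.

### 3.2 The chiral central charge

**Theorem 3.2 (An invariant of phases).** *The class $\mathcal P$ contains every invertible state and is closed under stacking and local automorphisms. On $\mathcal P$, the function $c$ has the following properties.*

1. *States in the same phase have the same value of $c$.*
2. *$c(\omega_1\widehat\otimes\omega_2)=c(\omega_1)+c(\omega_2)$.*
3. *$c(\omega)=0$ if the phase of $\omega$ contains a commuting state.*

Thus $c$ is a homomorphism from the group of two-dimensional invertible phases to $\mathbb R$.

### 3.3 Quantization for interacting fermions

**Theorem 3.3 (Thermal Hall quantization).** *In the setting of Subsection 2.4, let $|\lambda|\le\lambda_*$. Then $c(\omega_\lambda)=\nu/2$. Every edge of $\Phi_{\mathsf k}+\lambda\mathcal V$ is cold, for every choice of equilibrium states. Consequently,*
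$$
\rho_\beta(J_{a,w})-\rho_\infty(J_{a,w})=\frac{\pi\nu}{24}\,\beta^{-2}+O(w^{-\infty})\qquad(1\le w\le\beta),
$$
*uniformly in $a$, in the KMS state $\rho_\beta$, and in the ground state $\rho_\infty$.*

The threshold $\lambda_*$ is independent of the edge. By Theorems 3.1 and 3.2, the same value $c=\nu/2$ governs every cold edge of every state in the phase of $\omega_0$, however strong its bulk interactions.

**Corollary 3.4 (No commuting-projector description).** *An invertible state with $c\ne0$ is not in the phase of any commuting state. This applies to $\omega_\lambda$ whenever $\nu\neq0$. Moreover, states $\omega_\lambda$ with different values of $\nu$ lie in different phases.*

*Proof.* Combine Theorem 3.2 with $c(\omega_\lambda)=\nu/2$. ∎

No symmetry is imposed on the automorphisms or on the projections, and the commuting state may have anyons.

### 3.4 Discussion of the hypotheses

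A bulk gap does not by itself give (2.6). At a first-order transition, low-temperature states may lie in another phase. Section 7 proves (2.6) for all edges of the weakly interacting systems, and for all edges of a Hamiltonian that we construct for any invertible state.

The partner hypothesis is expected to hold for chiral phases with anyons as well, with the time-reversed state as partner. We do not prove this, so Theorem 3.1 is conditional for such phases.

We prove that $c$ is a half-integer for every phase containing a gapped quasifree ground state as in Subsection 2.4. All invertible fermionic phases are conjectured to be of this kind. For a hypothetical invertible phase outside this class, we prove the $T^2$ law and the invariance of $c$, but not its quantization.

Finally, our results concern equilibrium currents. We do not derive a time-dependent response formula.

### 3.5 Proof strategy

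**1. A Bloch theorem.** On a finite chain with Hamiltonian $K$ and total energy current $\mathcal J$, we construct a unitary that changes $K$ into $K+s\mathcal J$, up to an error of order $s^2$ per site. Applying this unitary to a long segment costs only a bounded energy at its two ends. Passivity for both signs of $s$ then forces the current to vanish.

**2. Commuting bulks.** The same argument cannot apply directly to a chiral edge. Cutting the Hamiltonian at depth $w$ creates a second edge, which carries the heat back. Commuting projections allow a cut that creates no second edge, because we can replace the terms near the cut by terms that preserve the bulk ground space. Hence every cold edge of a commuting state carries a negligible current.

**3. Universality.** After stacking with a fixed edge of a partner, the total current is negligible. All cold edges of $\omega$ therefore carry the same current, even if their bulk Hamiltonians differ.

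**4. Scaling.** Multiplying the Hamiltonian by $\kappa$ multiplies the current by $\kappa^2$ and the inverse temperature by $\kappa$. By Step 3, the current is unchanged. This forces the $T^2$ law.

### 3.6 Discussion of related literature

**Thermal Hall transport.** Kitaev [Ki06, Appendix D] discusses the edge energy current on the lattice and evaluates it for free fermions. He also introduces the filtered energy density used in Lemma 4.2 and argues that commuting Hamiltonians have $c=0$.

The closest earlier work is by Kapustin and Spodyneiko. They show that equilibrium energy currents vanish in one dimension [KSp19]. They also argue that the low-temperature thermal Hall coefficient is a relative invariant of gapped phases [KSp20]. Rescaling the Hamiltonian to change the temperature appears in their work. Their arguments assume decay of thermal correlations along a path of Hamiltonians. We need neither a path nor such decay, which matters because an interacting edge may have a correlation length exponential in $\beta$.

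**Charge transport.** Quantization of the electric Hall conductance is known for gapped interacting systems [HM15, GMP17]. Edge conductances have been determined for weak interactions under assumptions on the edge spectrum [AMP18, MP22]. These results rely on a conserved charge.

**Bloch theorems.** For charge currents, the variational proof uses a slowly varying gauge transformation [Wa19, BF21]. Our replacement for that transformation is a first-order version of the boost deformation of Bargheer, Beisert, and Loebbert [BBL09].

**Invariants of chiral states.** Kim, Shi, Kato, and Albert propose the modular commutator as a ground-state formula for $c$ [KSKA22], but it can take spurious values [GL24]. Sopenko constructs an index of invertible phases from permutations of replicas, proves that quasifree states with $\nu\not\equiv0\pmod{48}$ are nontrivial, and subsequently refines the index [So24, So25]. Its relation to the chiral central charge is stated there as a conjecture. Our invariant is defined by the heat current itself, and we do not compare it with his index. Kapustin and Fidkowski exclude commuting-projector models with nonzero electric Hall conductance [KFi20]. Corollary 3.4 requires no charge conservation.

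**Control of the bulk.** Proposition 7.2 is a thermal application of the detectability inequality of [T26]. Proposition 7.3 uses the parent Hamiltonian of an invertible state from [KSo20]. Its proof adapts the state-replacement argument of [BDDF22], recently extended in [CMS26], to positive temperature.

## 4 Dependence of the current on the cut and on the energy density

We first show that the position and depth of the cut are immaterial for an adapted Hamiltonian. We then reduce gapped bulk Hamiltonians to adapted ones.

**Lemma 4.1.** *For a cold edge with adapted bulk Hamiltonian and $w\le w'\le\beta$,*
$$
|\rho_\beta(J_{a,w})-\rho_\beta(J_{a',w'})|\le(1+|a-a'|)\,G(w). \tag{4.1}
$$

*Proof.* For $p_2\ge0$, approximate $\hat h_p$ by $\mathbb F_{B_r(p)}(h_p)$ with $r=\frac12\min\{\beta,p_2\}$. Adaptedness and (2.6) give $\rho_\beta(\hat h_p^2)\le G(\min\{\beta,p_2\})$. By Cauchy–Schwarz, $\rho_\beta([\hat h_p,\hat h_q])$ obeys a bound of the same form. It is also bounded by $G(|p-q|)$. Taking the geometric mean gives
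$$
|\rho_\beta([\hat h_p,\hat h_q])|\le G(|p-q|)\,G(\min\{\beta,y\}),\qquad y:=\max\{p_2,q_2\}\ge0. \tag{4.2}
$$
The difference $J_{a,w'}-J_{a,w}$ consists of the pairs with $w<y\le w'$. Summing (4.2) over these pairs proves (4.1) for $a=a'$.

For $a<a'$, put $X=\{a<p_1\le a',\ p_2\le w\}$. Then
$$
J_{a,w}-J_{a',w}=i\hat\delta(H_X)-i[H_{\mathrm U},H_X].
$$
The first term has zero expectation by stationarity. By (4.2), the expectation of the second is bounded by $(1+a'-a)G(w)$. ∎

**Lemma 4.2.** *Let $\omega$ be a gapped ground state of $h$. There are a Hamiltonian $h^\circ$ adapted to $\omega$ and constants $\mu_{a,w}$ with the following property. Every cold edge $(\hat h,\rho_\beta)$ of $h$ determines a cold edge $(\hat h^\circ,\rho_\beta)$ of $h^\circ$, whose current $J^\circ$ satisfies*
$$
|\rho_\beta(J_{a,w})-\mu_{a,w}-\rho_\beta(J^\circ_{a,w})|\le G(w)\qquad(\beta\ge w).
$$

*Proof.* Choose a real Schwartz function $f_0$ with integral one, whose Fourier transform is supported in an interval about zero shorter than the gap. Set
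$$
h_p^\circ=\int f_0(t)\tau_t(h_p)\,dt-\omega(h_p),\qquad
\hat h_p^\circ=\int f_0(t)\hat\tau_t(\hat h_p)\,dt-\mathbf 1_{\{p_2\ge0\}}\,\omega(h_p).
$$
The spectral theorem shows that $h^\circ$ is adapted. By (2.1) and (2.4), $\hat h^\circ$ is an edge of $h^\circ$.

Let $W(t)=\int_t^\infty f_0$ for $t>0$ and $W(t)=-\int_{-\infty}^tf_0$ for $t<0$. Integration by parts gives, up to a scalar,
$$
\hat h_p^\circ=\hat h_p+\sum_qz_{pq},\qquad z_{pq}:=\int W(t)\,\hat\tau_t\bigl(i[\hat h_q,\hat h_p]\bigr)\,dt=-z_{qp}.
$$
The operators $z_{pq}$ are localized at $p$, with norm at most $G(|p-q|)$. By antisymmetry, $\hat h^\circ$ and $\hat h$ generate the same dynamics.

Write $Z_{XY}=\sum_{p\in X,q\in Y}z_{pq}$. Up to scalars, $H^\circ_{\mathrm L}=H_{\mathrm L}+Z_{\mathrm{LR}}+Z_{\mathrm{LU}}$ and $H^\circ_{\mathrm R}=H_{\mathrm R}-Z_{\mathrm{LR}}+Z_{\mathrm{RU}}$. Expanding their commutator gives
$$
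J^\circ_{a,w}-J_{a,w}=-i\hat\delta(Z_{\mathrm{LR}})+Y,
$$
where
$$
-iY=[H_{\mathrm U},Z_{\mathrm{LR}}]+[H_{\mathrm L},Z_{\mathrm{RU}}]+[Z_{\mathrm{LU}},H_{\mathrm R}]+[Z_{\mathrm{LR}},Z_{\mathrm{LU}}+Z_{\mathrm{RU}}]+[Z_{\mathrm{LU}},Z_{\mathrm{RU}}].
$$
The term $\hat\delta(Z_{\mathrm{LR}})$ has zero expectation by stationarity. Every term of $Y$ involves sites in all three regions, so $Y$ is localized at the corner $(a,w)$, uniformly in $a$ and $w$. By (2.4), it differs by $G(w)$ from the same expression $Y^{\rm bulk}$ formed with $h$ and $\tau$. Now (2.6) proves the claim with $\mu_{a,w}=-\omega(Y^{\rm bulk})$. ∎

## 5 A Bloch theorem for the energy current

The following lemma provides the trial unitary. Its error is linear in the length of the chain.

**Lemma 5.1.** *Let $E_1,\dots,E_M$ be self-adjoint elements of a unital $C^*$-algebra, with $\|E_m\|\le\Lambda$ and $[E_m,E_l]=0$ for $|m-l|\ge2$. Put*
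$$
K=\sum_{m=1}^ME_m,\qquad j_m=i[E_m,E_{m+1}],\qquad \mathcal J=\sum_{m=1}^{M-1}j_m.
$$
*For $|s|\le1/\Lambda$, the unital $C^*$-algebra generated by the $E_m$ contains a unitary $V$ such that*
$$
\|V^*KV-K-s\mathcal J\|\le24\,s^2M\Lambda^3. \tag{5.1}
$$

*Proof.* Set $j_M=0$ and define
$$
E_m(s)=E_m+sj_m,\qquad K(s)=\sum_mE_m(s)=K+s\mathcal J,\qquad \Gamma(s)=\sum_m m\,E_m(s).
$$
Since $E_m(s)$ and $E_l(s)$ commute for $|m-l|\ge3$,
$$
\mathcal J(s):=i[K(s),\Gamma(s)]=\sum_{m<l\le m+2}(l-m)\,i[E_m(s),E_l(s)].
$$
The unbounded weights $m$ have cancelled, and $\mathcal J(0)=\mathcal J$. We have $\|E_m(s)-E_m\|\le2|s|\Lambda^2$ and $\|E_m(s)\|\le3\Lambda$. Each commutator therefore differs from its value at $s=0$ by at most $16|s|\Lambda^3$, and
$$
\|\mathcal J(s)-\mathcal J\|\le48|s|M\Lambda^3.
$$

Let $U(s)$ solve $U'(s)=-i\Gamma(s)U(s)$ with $U(0)=\mathbf 1$. Then
$$
\frac{d}{ds}\,U(s)^*K(s)U(s)=U(s)^*\bigl(\mathcal J-\mathcal J(s)\bigr)U(s).
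$$
Integration gives $\|U(s)^*K(s)U(s)-K\|\le24s^2M\Lambda^3$. Take $V=U(s)^*$. ∎

**Proposition 5.2.** *Every cold edge of a commuting state with adapted bulk Hamiltonian satisfies*
$$
\sup_a\ \sup_{\beta\in[w,\infty]}|\rho_\beta(J_{a,w})|\le G(w).
$$
*The function $G$ depends only on $r_0$, the number of modes, and the rapid functions in the hypotheses.*

*Proof.* Fix $N\in\mathbb N$, let $w$ be large, and set $M=\lceil w^N\rceil$. Write $\rho=\rho_\beta$ and $I=\rho(J_{a,w})$. In this proof, $\approx$ denotes equality up to $O(w^{-\infty})$, with constants that may depend on $N$. A sum of polynomially many such errors is again of this form.

*Step 1. Truncation.* Let $b=w/(100r_0)$ and $t_p=\mathbb F_{B_b(p)}(\hat h_p)$. Then $\|t_p-\hat h_p\|\approx0$. We use these operators for $p$ in the rectangle
$$
\mathcal R=\{a-w<p_1\le a+(M+1)w,\ -w\le p_2\le2w\}.
$$
Define two products of the commuting projections:
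$$
\Pi=\prod_{q\in\mathcal R^{(w)},\ q_2\ge w/2}\Pi_q,\qquad \Pi'=\prod_{q\in\mathcal R^{(w)},\ q_2\ge w/8}\Pi_q\ \le\ \Pi.
$$
By (2.6), $\rho(\Pi')\approx1$, and hence $\rho(\Pi)\approx1$. Adaptedness gives $\omega(t_p^2)\approx0$ for $p_2\ge w/4$. Applying (2.7) to $t_p^2$, we obtain
$$
\|t_p\Pi'\|\approx0\quad(p_2\ge w/4),\qquad \|t_p\Pi\|\approx0\quad(p_2>w). \tag{5.2}
$$

*Step 2. A chain that preserves the bulk ground space.* The maps
$$
A\longmapsto\Pi_qA\Pi_q+(\mathbf 1-\Pi_q)A(\mathbf 1-\Pi_q)
$$
are commuting contractions. Let $e_p$ be the result of applying them to $t_p$, for all $q$ occurring in $\Pi$. Only projections whose supports meet $B_b(p)$ act nontrivially. Thus $e_p$ is even, self-adjoint, and supported in $B_{w/50}(p)$. Moreover,
$$
[e_p,\Pi]=0,\qquad \Pi e_p\Pi=\Pi t_p\Pi,\qquad e_p=t_p\ \text{ if }p_2\le w/3. \tag{5.3}
$$
For $p_2\ge w/4$, (5.2) and (5.3) give $\|e_p\Pi'\|=\|\Pi t_p\Pi'\|\approx0$.

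We claim that, for $p,q\in\mathcal R$,
$$
\rho([e_p,e_q])\approx\rho([t_p,t_q]). \tag{5.4}
$$
Both sides vanish if $|p-q|>w/25$. Otherwise, either both sites have height at most $w/3$, or both have height at least $w/4$. In the first case the operators agree. In the second case all four operators approximately annihilate $\Pi'$, and both sides are negligible because $\rho(\Pi')\approx1$.

For $0\le m\le M+1$, let $E_m$ be the sum of the $e_p$ with
$$
a+(m-1)w<p_1\le a+mw,\qquad -w\le p_2\le w.
$$
These blocks satisfy the assumptions of Lemma 5.1 with $\Lambda=Cw^2$. By (5.4) and Lemma 4.1,
$$
\rho\bigl(i[E_m,E_{m+1}]\bigr)\approx\rho(J_{a+mw,w})\approx I. \tag{5.5}
$$

*Step 3. Passivity.* Let $V$ be the unitary of Lemma 5.1 for $E_1,\dots,E_M$. It is local and even, and it commutes with $\Pi$. Hence both $\rho$ and $\rho(V^*\cdot V)$ give $\Pi$ expectation $\approx1$.

In either state, (5.2) shows that the $t_p$ with $p_2>w$ have negligible expectation. By (5.3), the remaining $t_p$ can be replaced by $e_p$. The commutators $[\hat h_p,V]$ with $p\notin\mathcal R$ have a negligible sum, since these terms are either far from the support of $V$ or deep in the lower half-plane. Therefore (2.3) gives
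$$
0\le\rho\bigl(V^*\hat\delta(V)\bigr)\approx\sum_{p\in\mathcal R}\rho(V^*t_pV-t_p)\approx\sum_{m=0}^{M+1}\rho(V^*E_mV-E_m).
$$
The blocks $m=0$ and $m=M+1$ contribute at most $4\Lambda$. Using (5.1) and (5.5) for the others, we find
$$
0\le s(M-1)I+24s^2M\Lambda^3+4\Lambda+O(w^{-\infty}).
$$
Choose $s=\pm1/(\Lambda\sqrt M)$ with the sign opposite to that of $I$. Then
$$
|I|\le C_N\Lambda^2M^{-1/2}\le C_N'\,w^{4-N/2}.
$$
Since $N$ is arbitrary, the proposition follows. ∎

## 6 Proof of the universal law

We combine Proposition 5.2 with three operations on cold edges that have adapted bulk Hamiltonians.

**Stacking.** The stack of cold edges of $\omega$ and $\omega'$ is a cold edge of $\omega\widehat\otimes\omega'$. Even operators in different layers commute, so the currents add.

**Transport.** If $\alpha$ is a local automorphism, then $\alpha^{-1}(h_p)$, $\alpha^{-1}(\hat h_p)$, and $\rho_\beta\circ\alpha$ form a cold edge of $\omega\circ\alpha$ with the same expected current. To check (2.6), approximate $\alpha(A)$ in $\mathcal A_{X^{(r)}}$ with $r=\frac12\min\{\beta,D\}$.

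**Rescaling.** For $\kappa\in[1,2]$, the Hamiltonian $\kappa\hat h$ with the states $\beta\mapsto\rho_{\kappa\beta}$ is a cold edge of $\omega$, with bounds uniform in $\kappa$. Its current operator is $\kappa^2J_{a,w}$.

*Proof of Theorem 3.1.* By Lemma 4.2, we may assume that all bulk Hamiltonians are adapted. Fix a partner of $\omega$ and one of its cold edges, with states $\rho'_\beta$ and current $J'$.

Take any cold edge of $\omega$. Rescale it, stack it with the fixed edge, and transport the result to a cold edge of a commuting state. Proposition 5.2 gives
$$
\bigl|\kappa^2\rho_{\kappa\beta}(J_{a,w})+\rho'_\beta(J'_{a,w})\bigr|\le G(w)\qquad(1\le\kappa\le2,\ \beta\ge w), \tag{6.1}
$$
uniformly in $a$. Subtracting the case $\kappa=1$ yields
$$
\bigl|\kappa^2\rho_{\kappa\beta}(J_{a,w})-\rho_\beta(J_{a,w})\bigr|\le G(w). \tag{6.2}
$$
For $\beta=\infty$ and $\kappa=2$, this proves $\rho_\infty(J_{a,w})=O(w^{-\infty})$.

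For finite $\beta$, set $y_a(\beta)=\beta^2\rho_\beta(J_{a,\beta})$. Use (6.2) with $w=\beta$, and use Lemma 4.1 to change the depth of the cut from $\beta$ to $\kappa\beta$. We obtain
$$
|y_a(\kappa\beta)-y_a(\beta)|\le G(\beta)\qquad(1\le\kappa\le2).
$$
Summation along a dyadic sequence shows that $y_a(\beta)$ converges as $\beta\to\infty$, with error $G(\beta)$ uniformly in $a$. By Lemma 4.1, the limit is independent of $a$. Denote it by $\frac{\pi}{12}c$. By (6.1),
$$
\frac{\pi}{12}\,c=-\lim_{\beta\to\infty}\beta^2\rho'_\beta(J'_{0,\beta}). \tag{6.3}
$$
The right-hand side does not involve the chosen edge of $\omega$, its bulk Hamiltonian, or its equilibrium states. Hence $c=c(\omega)$ is the same for all cold edges of $\omega$.

Finally, Lemma 4.1 changes the depth of the cut from $\beta$ to any $w\le\beta$ at a cost $G(w)$. This proves (3.1). ∎

## 7 Low-temperature states in the bulk

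In this section we verify (2.6). Throughout, $(\omega\widehat\otimes\omega')\circ\alpha=\Omega$ for a local automorphism $\alpha$, and $\tilde n_p=\alpha(n_p)$.

**Lemma 7.1.** *Suppose that states $\varrho_\beta$ on the stack satisfy*
$$
\varrho_\beta(\tilde n_p)\le G(\min\{\beta,p_2\})\qquad(p_2\ge0). \tag{7.1}
$$
*Then their restrictions to the first layer satisfy (2.6).*

*Proof.* Let $r=\frac12\min\{\beta,D\}$ and $A'=\mathbb F_{X^{(r)}}\alpha^{-1}(A)$. Then $\|A'-\alpha^{-1}(A)\|\le|X|\|A\|G(r)$. The vacuum projection $P$ on $X^{(r)}$ satisfies $PA'P=\Omega(A')P$ and $\mathbf 1-P\le\sum_{p\in X^{(r)}}n_p$. Cauchy–Schwarz gives
$$
|\varrho_\beta(\alpha(A'))-\Omega(A')|\le4\|A\|\Bigl(\sum_{p\in X^{(r)}}\varrho_\beta(\tilde n_p)\Bigr)^{1/2}.
$$
Now use (7.1) and $|X^{(r)}|\le|X|(2r+1)^2$. ∎

### 7.1 Weakly interacting fermions

**Proposition 7.2.** *In the setting of Subsection 2.4, every edge of $\Phi_{\mathsf k}+\lambda\mathcal V$ is cold, uniformly in the choice of equilibrium states.*

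*Proof.* Let $\varrho_\beta$ be the stack of $\rho_\beta$ with an equilibrium state of the auxiliary layer on the whole plane, at the same $\beta$. Define $\hat F_{p,j}$ as in (T3), with $\hat\tau$ in place of $\tau$.

In the GNS representation of $\varrho_\beta$, the vector $\pi(\hat F_{p,j})\psi$ lies in the spectral subspace $L\le-3g/4$. For $\beta=\infty$ it vanishes. For finite $\beta$, (2.2) gives
$$
\varrho_\beta(\hat F_{p,j}^*\hat F_{p,j})\le e^{-3\beta g/4}\,\|f\|_{L^1}^2.
$$
The comparison (2.4), applied on the stack, gives $\|\hat F_{p,j}-F_{p,j}\|\le G(p_2)$ for $p_2\ge0$.

Put $u_p=\varrho_\beta(\tilde n_p)$. Taking expectations in (2.8), we find
$$
u\le v+\mathscr Ku,\qquad v_p=Ce^{-3\beta g/4}+G(\max\{p_2,0\}).
$$
Since $u$ is bounded, iteration gives $u\le\sum_{n\ge0}\mathscr K^nv$. The weight in (T3) is submultiplicative, so the kernel $\sum_n\mathscr K^n$ has bounded weighted row sums. This proves (7.1), and Lemma 7.1 applies. ∎

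### 7.2 Invertible states

**Proposition 7.3.** *Let $\omega$ be invertible, and define*
$$
h_p:=(\operatorname{id}\widehat\otimes\,\omega')(\tilde n_p).
$$
*Then $h$ is adapted to $\omega$, and every edge of $h$ is cold, uniformly in the choice of equilibrium states.*

*Proof.* The operators $h_p$ are even, nonnegative, and localized. Since $\omega(h_p)=\Omega(n_p)=0$, we also have $\omega(h_p^2)=0$.

Fix an edge and an equilibrium state $\rho_\beta$. Add a third layer with as many modes as the first two together, and set
$$
\varrho=\rho_\beta\widehat\otimes\omega'\widehat\otimes\Omega.
$$
Extend $\alpha$ by the identity on the third layer, and let $\hat\delta$ act only on the first layer. Put
$$
u_q=\varrho(\tilde n_q)=\rho_\beta(h_q),\qquad u(X)=\sum_{q\in X}u_q.
$$

Fix $p$ with $p_2\ge0$, and let $R=\min\{\beta^{1/3},p_2/10\}$. We must show that $u_p=O(R^{-\infty})$, and may assume that $R$ is large. Write $B_r=B_r(p)$ and take $r\in[R,2R]$.

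Let $V_0$ be the second quantization of the map that exchanges, on $B_r$, the modes of the first two layers with those of the third. It is even and fixes the local vacuum. Put $V=\alpha(V_0)$. We estimate the energy change $\Delta:=\varrho(V^*\hat\delta(V))$ from both sides.

*Lower bound.* For real $x$ and finite $\beta\ge1$,
$$
x\ge-\tfrac18-e^{-\beta/8}e^{-\beta x}.
$$
Let $A$ be an operator on the three layers, supported in $B_{3R}$. Expand it in Majorana monomials of the last two layers. There are at most $e^{CR^2}$ terms, with coefficients of norm at most $\|A\|$. Thus (2.2), applied in the first layer, gives $\|e^{-\beta L/2}\pi(A)\psi\|\le e^{CR^2}\|A\|$. It follows that
$$
\varrho\bigl(A^*\hat\delta(A)\bigr)\ge-\tfrac18\varrho(A^*A)-e^{2CR^2-\beta/8}\|A\|^2. \tag{7.2}
$$
Since $\beta\ge R^3$, the last term is $O(R^{-\infty})\|A\|^2$. For $\beta=\infty$, the left-hand side is nonnegative.

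Take $A=\mathbb F_{B_{3R}}(V-\mathbf 1)$. By locality, $A$ and $\hat\delta(A)$ differ from $V-\mathbf 1$ and $\hat\delta(V)$ by $O(R^{-\infty})$. Stationarity gives $\Delta=\varrho\bigl((V-\mathbf 1)^*\hat\delta(V-\mathbf 1)\bigr)$. Because $V_0$ fixes the local vacuum, $\varrho\bigl((V-\mathbf 1)^*(V-\mathbf 1)\bigr)\le4u(B_r)$. Hence
$$
\Delta\ge-\tfrac12u(B_r)-O(R^{-\infty}). \tag{7.3}
$$

*Upper bound.* The state $\varrho'=\varrho(V^*\cdot V)$ satisfies $\varrho'(\tilde n_q)=0$ for $q\in B_r$ and $\varrho'(\tilde n_q)=u_q$ otherwise.

Put $b=R^{1/4}$ and $t=\mathbb F_{B_b(q)}\alpha^{-1}(h_q)\ge0$, and let $P$ be the vacuum projection of the first two layers on $B_b(q)$. Then $PtP=\Omega(t)P$ with $\Omega(t)\le G(b)$. The inequality $t\le2PtP+2\|t\|(\mathbf 1-P)$ therefore yields
$$
h_q\le C\sum_{z\in B_b(q)}\tilde n_z+G(b). \tag{7.4}
$$
By locality and $p_2\ge10R$,
$$
\Delta=\sum_{q\in B_{r+b}}\bigl(\varrho'(h_q)-u_q\bigr)+O(R^{-\infty}).
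$$
Applying (7.4) in the state $\varrho'$, we obtain
$$
\Delta\le-u(B_r)+Cb^2\bigl(u(B_{r+2b})-u(B_r)\bigr)+O(R^{-\infty}). \tag{7.5}
$$

*Iteration.* Combining (7.3) and (7.5) gives, for some $c_0>0$ and all $r\in[R,2R]$,
$$
u(B_r)\le(1-c_0b^{-2})\,u(B_{r+2b})+O(R^{-\infty}).
$$
Iterate $\lfloor R/(2b)\rfloor$ times, starting at $r=R$. Since $u(B_{2R})\le CR^2$,
$$
u_p\le CR^2e^{-c_0R^{1/4}/2}+O(R^{-\infty})=O(R^{-\infty}).
$$
This is (7.1), and Lemma 7.1 completes the proof. ∎

## 8 Invariance and the value of the chiral central charge

*Proof of Theorem 3.2.* If $\omega$ is invertible with inverse $\omega'$, Proposition 7.3 gives cold edges for both states. Since $\Omega$ is commuting, $\omega'$ is a partner of $\omega$, and $\omega\in\mathcal P$.

The stacking and transport operations of Section 6 show that $\mathcal P$ is closed under stacking and local automorphisms. They also show that $c$ is additive and invariant under local automorphisms.

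The vacuum has the cold edge $\hat h_p=\mathbf 1_{\{p_2\ge0\}}n_p$, whose current is zero. Thus $c(\Omega)=0$, and $c$ is constant on phases.

If the phase of $\omega$ contains a commuting state, then a Fock vacuum is a partner of $\omega$. Using this partner in (6.3) gives $c(\omega)=0$. ∎

*Proof of Theorem 3.3.* By (T2), $\omega_\lambda$ is invertible. By (T1) and Theorem 3.2, $c(\omega_\lambda)=c(\omega_0)$. In view of Proposition 7.2 and Theorem 3.1, it remains to compute $c(\omega_0)$ on one edge of the free system.

Take $\hat h_p=Q(\frac12\{\mathbf 1_{\{p\}},\hat{\mathsf k}\})$, where $\hat{\mathsf k}$ is extended by zero to the lower half-plane. Let $\rho_\beta$ be its quasifree KMS state. For finite matrices, and by continuity for the trace-class operators used below,
$$
[Q(x),Q(y)]=Q([x,y]),\qquad \rho_\beta(Q(x))=\tfrac12\operatorname{tr}\bigl(x\,\varphi_\beta(\hat{\mathsf k})\bigr),\qquad \varphi_\beta(E)=\frac1{1+e^{\beta E}}.
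$$
Put $\mathsf k_X=\frac12\{\mathbf 1_X,\hat{\mathsf k}\}$ and $\phi=\varphi_\beta-\varphi_{2\beta}$. For the cut with $a=0$ and $w=\beta$,
$$
\rho_\beta(J_{0,\beta})-\rho_{2\beta}(J_{0,\beta})=\tfrac12\operatorname{tr}\bigl(\phi(\hat{\mathsf k})\,i[\mathsf k_{\mathrm L},\mathsf k_{\mathrm R}]\bigr). \tag{8.1}
$$
The commutator is supported in the upper half-plane and has trace norm $O(\beta)$. We now regard $\hat{\mathsf k}$ as an operator on that half-plane.

Fix $\chi\in C_c^\infty(-g,g)$ equal to one near zero. Since $|\phi(E)|\le e^{-\beta|E|}$, replacing $\phi$ by $\chi^2\phi$ in (8.1) causes an exponentially small error.

We have $\chi(\mathsf k)=0$. Comparing $e^{it\hat{\mathsf k}}$ with $e^{it\mathsf k}$ and integrating against the Fourier transform of $\chi$ shows that the kernel of $\chi(\hat{\mathsf k})$ decays rapidly, both away from the diagonal and away from the edge. We may therefore remove the restriction $p_2\le\beta$ from $\mathrm L$ and $\mathrm R$, with error $O(\beta^{-\infty})$. After this replacement, $\mathsf k_{\mathrm L}+\mathsf k_{\mathrm R}=\hat{\mathsf k}$, and
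$$
i[\mathsf k_{\mathrm L},\mathsf k_{\mathrm R}]=\tfrac12\bigl\{\hat{\mathsf k},\,i[\hat{\mathsf k},\mathbf 1_+]\bigr\}.
$$

Cyclicity of the trace and (2.9) now evaluate (8.1), up to $O(\beta^{-\infty})$, as
$$
\frac{\nu}{4\pi}\int E\,\phi(E)\,dE=\frac{\nu}{4\pi}\cdot\frac{\pi^2}{6}\bigl(\beta^{-2}-(2\beta)^{-2}\bigr).
$$
By Theorem 3.1, the left-hand side of (8.1) equals $\frac{\pi}{12}c(\omega_0)\bigl(\beta^{-2}-(2\beta)^{-2}\bigr)+O(\beta^{-\infty})$. Hence $c(\omega_0)=\nu/2$. ∎

## References

[AMP18] G. Antinucci, V. Mastropietro, M. Porta, Universal edge transport in interacting Hall systems, *Commun. Math. Phys.* 362 (2018).

[BBL09] T. Bargheer, N. Beisert, F. Loebbert, Long-range deformations for integrable spin chains, *J. Phys. A* 42 (2009).

[BDDF22] S. Bachmann, W. De Roeck, B. Donvil, M. Fraas, Stability of invertible, frustration-free ground states against large perturbations, *Quantum* 6 (2022).

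[BF21] S. Bachmann, M. Fraas, On the absence of stationary currents, *Rev. Math. Phys.* 33 (2021).

[BHM10] S. Bravyi, M. B. Hastings, S. Michalakis, Topological quantum order: stability under local perturbations, *J. Math. Phys.* 51 (2010).

[BR97] O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, 2nd ed., Springer (1997).

[BTW] L. Becker, S. Teufel, M. Wesle, Automorphic equivalence within gapped phases of infinitely extended fermion systems, arXiv preprint (2025).

[CHZ02] A. Cappelli, M. Huerta, G. R. Zemba, Thermal transport in chiral conformal theories and hierarchical quantum Hall states, *Nucl. Phys. B* 636 (2002).

[CMS26] Á. Capel, T. Möbus, K. Schmidt-Brauns, Local ground-state stability under distant perturbations and weak errors in long-range quantum systems, arXiv:2612.06286.

[EG02] P. Elbau, G. M. Graf, Equality of bulk and edge Hall conductance revisited, *Commun. Math. Phys.* 229 (2002).

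[GL24] J. Gass, M. Levin, Many-body systems with spurious modular commutator, arXiv preprint (2024).

[GMP17] A. Giuliani, V. Mastropietro, M. Porta, Universality of the Hall conductivity in interacting electron systems, *Commun. Math. Phys.* 349 (2017).

[HM15] M. B. Hastings, S. Michalakis, Quantization of Hall conductance for interacting electrons on a torus, *Commun. Math. Phys.* 334 (2015).

[KF97] C. L. Kane, M. P. A. Fisher, Quantized thermal transport in the fractional quantum Hall effect, *Phys. Rev. B* 55 (1997).

[KFi20] A. Kapustin, L. Fidkowski, Local commuting projector Hamiltonians and the quantum Hall effect, *Commun. Math. Phys.* 373 (2020).

[Ki06] A. Kitaev, Anyons in an exactly solved model and beyond, *Ann. Phys.* 321 (2006).

[KSKA22] I. H. Kim, B. Shi, K. Kato, V. V. Albert, Chiral central charge from a single bulk wave function, *Phys. Rev. Lett.* 128 (2022).

[KSo20] A. Kapustin, N. Sopenko, Hall conductance and the statistics of flux insertions in gapped interacting lattice systems, *J. Math. Phys.* 61 (2020).

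[KSo22] A. Kapustin, N. Sopenko, Local Noether theorem for quantum lattice systems and topological invariants of gapped states, *J. Math. Phys.* 63 (2022).

[KSp19] A. Kapustin, L. Spodyneiko, Absence of energy currents in an equilibrium state and chiral anomalies, *Phys. Rev. Lett.* 123 (2019).

[KSp20] A. Kapustin, L. Spodyneiko, Thermal Hall conductance and a relative topological invariant of gapped two-dimensional systems, *Phys. Rev. B* 101 (2020).

[MP22] V. Mastropietro, M. Porta, Multi-channel Luttinger liquids at the edge of quantum Hall systems, *Commun. Math. Phys.* 395 (2022).

[PW78] W. Pusz, S. L. Woronowicz, Passive states and KMS states for general quantum systems, *Commun. Math. Phys.* 58 (1978).

[RG00] N. Read, D. Green, Paired states of fermions in two dimensions with breaking of parity and time-reversal symmetries and the fractional quantum Hall effect, *Phys. Rev. B* 61 (2000).

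[So24] N. Sopenko, An index for invertible phases of two-dimensional many-body quantum systems, arXiv preprint (2024).

[So25] N. Sopenko, Reflection positivity and a refined index for 2d invertible phases, arXiv preprint (2025).

[T26] S. Teufel, Local determination of low-energy states in gapped fermion systems with weak long-range interactions, arXiv preprint (2026).

[Wa19] H. Watanabe, A proof of the Bloch theorem for lattice models, *J. Stat. Phys.* 177 (2019).
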